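\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}

\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\renewcommand\S{\mathbb{S}}
\newcommand\les{\lesssim}
\newcommand\ges{\gtrsim}
\newcommand\la{\langle}
\newcommand\ra{\rangle}
\newcommand\e{\mathbf{e}}
\newcommand\ve{\varepsilon}
\newcommand\cE{\mathcal{E}}
\newcommand\cV{\mathcal{V}}
\newcommand\cN{\mathcal{N}}
\newcommand\cK{\mathcal{K}}
\newcommand\cH{\mathcal{H}}
\newcommand\cC{\mathcal{C}}
\renewcommand\Re{\operatorname{Re}}
\renewcommand\Im{\operatorname{Im}}
\DeclareMathOperator{\sech}{sech}

\newtheorem{theo}{Theorem}
\numberwithin{theo}{section}
\newtheorem{lema}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\numberwithin{equation}{section}

\begin{document}
\title[Equivariant Schr\"odinger maps of large energy]{The threshold theorem and soliton resolution for equivariant Schr\"odinger maps}
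\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that $m$-equivariant Schr\"odinger maps from $\R^{2+1}$ to $\S^2$ of degree zero and energy less than $8\pi m$ are global and scatter, and that this constant is optimal. With no restriction on the degree or on the size of the energy, every equivariant solution resolves, continuously in time, into harmonic maps and radiation. If $m\ge2$, every solution is global.
\end{abstract}

\maketitle

\section{Introduction}

The Schr\"odinger map equation for $u:\R^{2+1}\to\S^2\subset\R^3$ is
\begin{equation}\label{SM}
u_t=u\times\Delta u,\qquad u(0)=u_0 .
\end{equation}
The flow preserves $E(u)=\frac12\int|\nabla u|^2dx$, and so does the rescaling $u(\lambda^2t,\lambda x)$, which makes the problem energy critical. Smooth data give local solutions \cite{SSB,McG}, and data of small energy give global ones \cite{BIKT11}.

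Our subject is large \emph{equivariant} solutions. Fix an integer $m\ge1$, let $\vec i,\vec j,\vec k$ be the standard basis of $\R^3$, and put $Ru=\vec k\times u$. An $m$-equivariant map has the form $e^{m\theta R}u(s)$, where $(r,\theta)$ are polar coordinates and $s=\log r$. We identify the map with its profile $u(s)$ and write $u_\perp=u_1+iu_2$. Then
\begin{equation}\label{prof}
e^{2s}u_t=u\times(u_{ss}+m^2u_3\vec k),\qquad
E(u)=\pi\int_\R\big(|u_s|^2+m^2|u_\perp|^2\big)\,ds .
\end{equation}
A profile of finite energy has limits $u(\pm\infty)\in\{\vec k,-\vec k\}$, and the map has degree zero when they agree. Since $u\mapsto(u_1,-u_2,-u_3)$ is a symmetry of \eqref{prof}, we may assume $u(+\infty)=\vec k$. The set of these profiles is denoted by $\cE$, and distances in it are measured by the $\dot H^1\cap L^\infty$ norm
\[
\|u\|_\cE=\|u_s\|_{L^2(ds)}+\|u_\perp\|_{L^2(ds)}+\|u\|_{L^\infty}.
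\]
Each $u_0\in\cE$ generates a maximal solution $u\in C((t_-,t_+);\cE)$, which is the unique limit of smooth solutions; see Proposition \ref{CT}.

Two kinds of objects are expected to describe the dynamics. The \emph{solitons} are the harmonic maps
\[
Q^{\pm}_{\sigma,\alpha}(s)=e^{\alpha R}\big(\sech m(s-\sigma),\,0,\,\pm\tanh m(s-\sigma)\big),
\]
which have energy $4\pi m$ and length scale $e^\sigma$. The \emph{free waves} are the solutions of the linearization at $\vec k$,
\[
u_{lin}(t)=(\Re z(t),\Im z(t),1),\qquad z(t)=e^{itH_m}z_+,\quad z_+\in H^1(ds),
\]
where $H_k=\partial_r^2+r^{-1}\partial_r-k^2r^{-2}$. We say that $u$ \emph{scatters} forward if $t_+=\infty$ and $\|u(t)-u_{lin}(t)\|_\cE\to0$ for some free wave.

Bejenaru, Ionescu, Kenig and Tataru \cite{BIKT} proved global existence and scattering, in a Coulomb frame, for $m=1$ and $E<4\pi$. They conjectured that in degree zero the right bound is $8\pi$, a range in which their virial identity has no sign. Our first result proves this conjecture.

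\begin{theo}\label{MT}
Let $m\ge1$.

i) If $u_0\in\cE$ has degree zero and $E(u_0)<8\pi m$, then the solution is global, it scatters in both time directions, and
$\|\nabla u\|_{L^4(\R\times\R^2)}\le C(m,E(u_0))$.
If $u_0-\vec k$ is a Schwartz function on $\R^2$, then so is $u(t)-\vec k$ for all $t$.

ii) For every $\epsilon>0$ there is a smooth $u_0\in\cE$ of degree zero, constant outside a compact set, such that $E(u_0)<8\pi m+\epsilon$ and the solution does not scatter forward.
\end{theo}

In fact we describe all solutions, that is, we prove the soliton resolution conjecture in the equivariant class.

\begin{theo}\label{SR}
Let $m\ge1$ and $u_0\in\cE$. There are an integer $N\ge0$, alternating signs $\iota_1,\dots,\iota_N$, and continuous functions $\sigma_j(t),\alpha_j(t)$ such that, as $t\to t_+$,
\begin{equation}\label{res}
\Big\|u(t)-u_{rad}(t)-\sum_{j=1}^N\big(Q^{\iota_j}_{\sigma_j(t),\alpha_j(t)}-\iota_j\vec k\big)\Big\|_\cE\to0,
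\qquad \sigma_{j+1}(t)-\sigma_j(t)\to\infty .
\end{equation}

i) If $t_+=\infty$, then $u_{rad}$ is a free wave and $e^{\sigma_j(t)}=o(\sqrt t)$ for all $j$.

ii) If $t_+<\infty$, then $u_{rad}=u^*\in\cE$ is independent of time, $N\ge1$, and $e^{\sigma_j(t)}=o(\sqrt{t_+-t})$ for all $j$.
\end{theo}

\begin{theo}\label{GR}
If $m\ge2$, then the solution is global for every $u_0\in\cE$.
\end{theo}

Theorem \ref{GR} fails for $m=1$, by the blow-up constructions of Merle, Rapha\"el and Rodnianski \cite{MRR} and Perelman \cite{Pe}; see also \cite{JXYZ}. For data close to one soliton it is due to Gustafson, Kang, Nakanishi and Tsai \cite{GKT,GNT} when $m\ge3$, and to Bejenaru, Pillai and Tataru \cite{BPT} when $m=2$. The flow near the soliton with $m=1$ is studied in \cite{BT}. Results at arbitrary energy were known in settings without solitons, namely for radial maps, by Gustafson and Koo \cite{GK}, and for the hyperbolic target \cite{BIKTH}.

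For $m\ge3$, Yin \cite{Yin} has constructed solutions as in \eqref{res} with any number of solitons. The case $N=2$ shows that scattering can fail at energy exactly $8\pi m$. We do not decide this endpoint question for $m=1,2$. The symmetry assumption cannot be dropped from Theorem \ref{MT}: Wei \cite{Wei} and Chung and Han \cite{CH} found non-scattering solutions of degree zero with energy below $4\pi$. For equivariant wave maps, the analogues of Theorems \ref{MT} i) and \ref{SR} are in \cite{CKLS} and \cite{JL}. For the self-dual Chern--Simons--Schr\"odinger equation, a resolution theorem in a weighted class is proved in \cite{KKO}.

All three theorems come from one a priori estimate, Theorem \ref{Mor}, and no minimal counterexample is used. We begin with a virial identity one derivative above that of \cite{BIKT}. For radial maps it was found in \cite{GK}; we show that it has a sign for all equivariant maps. The energy does not control the corresponding momentum, so we truncate it, in effect replacing the generator of dilations by a bounded function of it. Such observables are familiar in scattering theory, see \cite{So}. Here the essential point is to make the truncation through a quadratic form in the tension field. All errors then vanish to second order on harmonic maps, and can be absorbed at any energy. As a consequence, a field which vanishes exactly on harmonic maps always scatters.

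\subsection{Definitions and notations.}
The spaces $L^p$, $H^\beta$ and all unmarked integrals refer to $(\R,ds)$. We write $L^p_x$ for $L^p(\R^2)$, and time comes first in mixed norms. We set $\la f,g\ra=\Re\int\bar fg\,ds$, $D=-i\partial_s$ and $\la\xi\ra=(1+\xi^2)^{1/2}$, and the Fourier transform is unitary. For $\kappa>0$ the operator $G_\kappa=(\partial_s+\kappa)^{-1}$ is convolution with $e^{-\kappa s}1_{s>0}$. Thus $\kappa G_\kappa$ and $\partial_sG_\kappa$ are bounded on every $L^p$, uniformly in $\kappa$. The $2$-variation of a function of time is
\[
[f]_2=\sup_{t_0<\dots<t_n}\Big(\sum_j\|f(t_{j+1})-f(t_j)\|^2\Big)^{1/2}.
\]
Implicit constants may depend on $m$. A solution is called \emph{regular} if $u-\vec k$ is a smooth function of time with values in the Schwartz space on $\R^2$.

\section{The Coulomb gauge in logarithmic coordinates}

We use the frame of Chang, Shatah and Uhlenbeck \cite{CSU} and, up to a factor $r$, the variables of \cite{BIKT}.

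\subsection{The frame}
Let $v$ be a unit tangent field which is parallel along $s\mapsto u(s)$, and let $\e=v+i\,u\times v$. Define
\[
\phi=u_s\cdot\e,\qquad \eta=m\,\vec k\cdot\e,\qquad a=mu_3,\qquad \phi^\pm=\phi\pm\eta .
\]
Then $|\eta|=m|u_\perp|$, $E=\pi\int(|\phi|^2+|\eta|^2)$, and
\begin{equation}\label{ode}
u_s=\Re(\bar\phi\e),\quad \e_s=-\phi u,\quad \eta_s=-a\phi,\quad a_s=\Re(\phi\bar\eta),\quad |\eta|^2+a^2=m^2 .
\end{equation}
The horizontal components of $\e_s$ are $O(|\phi||\eta|)$, and so are $a_s$ and $\partial_s|\eta|^2$. Hence $\e$ has limits at $\pm\infty$, and
\begin{equation}\label{tail}
|u(s)-u(\pm\infty)|+|\e(s)-\e(\pm\infty)|\les\Big|\int_s^{\pm\infty}|\phi||\eta|\Big|^{1/2}.
\end{equation}
For $u\in\cE$ we fix the frame by $\e(+\infty)=\vec i+i\vec j$.

\begin{lema}\label{homeo}
A sequence $u_n$ converges in $\cE$ if and only if $(\phi_n,\eta_n)$ converges in $L^2$. The limiting fields are those of the limiting map, and the frames converge uniformly.
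\end{lema}

\begin{proof}
Under either hypothesis, \eqref{tail} and the Arzel\`a--Ascoli theorem make $(u_n,\e_n)$ precompact in $L^\infty$. Any limit solves the first two equations of \eqref{ode}, with either $u$ or $\phi$ prescribed. It is unique, because two such solutions stay at constant distance and agree at $+\infty$. So $(u_n,\e_n)$ converges uniformly. The lemma now follows from $\phi=u_s\cdot\e$, $u_s=\Re(\bar\phi\e)$ and $|\eta|=m|u_\perp|$.
\end{proof}

The tension field is represented by $T=(u_{ss}+m^2u_3\vec k)\cdot\e\in H^{-1}$. By \eqref{ode},
\begin{equation}\label{T}
T=\phi_s+a\eta=(\partial_s\pm a)\phi^\pm,\qquad u_s\pm m(\vec k-u_3u)=\Re(\overline{\phi^\pm}\e).
\end{equation}
A nonconstant profile of finite energy with $T=0$ is a soliton. Indeed, $\phi^+\phi^-$ is then constant and integrable, hence zero. Each factor solves a linear homogeneous ODE, so one of them vanishes identically. This gives $u_s=\pm m(\vec k-u_3u)$, whose nonconstant solutions are the $Q^\pm_{\sigma,\alpha}$.

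\subsection{The evolution equations}
Let $u$ be a regular solution and put
\[
Y=e^{-s}T,\qquad \tau=e^{-2s}T,\qquad a_0=a(-\infty)\in\{m,-m\}.
\]
The frame $e^{ia_0\theta}e^{m\theta R}\e$ is obtained by radial parallel transport from the origin, so it is smooth on $\R^2$. The functions $\phi,\eta,\tau$ and their $s$-derivatives are $O(e^s)$ at $-\infty$, and they decay faster than any exponential at $+\infty$. This justifies the integrations by parts below.

We have $u_t=\Re(\overline{i\tau}\,\e)$ and $\e_t=-i\tau u-iA_0\e$, where $A_0$ is real and $A_0(+\infty)=0$. Let $D_t=\partial_t+iA_0$. The third components of these equations and the identity $\e_{st}=\e_{ts}$ give
\begin{equation}\label{dt}
D_t\phi=i\tau_s,\quad D_t\eta=-ia\tau,\quad a_t=-\Im(\tau\bar\eta),\quad \partial_sA_0=-\Re(\phi\bar\tau).
\end{equation}
The function $h=|\phi|^2-|\eta|^2$ satisfies $h_s=2\Re(\bar\phi T)$. Therefore
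\begin{equation}\label{A0}
e^{2s}A_0=-\tfrac12h+B,\qquad B(s)=\int_s^\infty e^{2(s-s')}h(s')\,ds' .
\end{equation}
Applying $D_t$ to $T=\phi_s+a\eta$, and using $D_t\partial_s=\partial_sD_t-i\partial_sA_0$, we find
\begin{equation}\label{DT}
D_tT=i\Big(\tau_{ss}-a^2\tau+\tfrac12(|\phi|^2+|\eta|^2)\tau+\tfrac12(\phi^2-\eta^2)\bar\tau\Big).
\end{equation}
By \eqref{A0} this is the same as
\begin{equation}\label{Teq}
\begin{split}
T_t&=i(\partial_s^2-m^2)(e^{-2s}T)+ie^{-2s}\cV T,\\
\cV X&=(|\phi|^2+|\eta|^2-B)X+\tfrac12(\phi^2-\eta^2)\bar X .
\end{split}
\end{equation}
Finally, by \eqref{T} and \eqref{dt}, the fields $\psi^\pm=e^{-s}\phi^\pm$ solve
\begin{equation}\label{psieq}
(i\partial_t+H_{1\pm a_0})\psi^\pm=V^\pm\psi^\pm,\qquad
V^\pm=A_0+\frac{(a-a_0)(a+a_0\pm2)\mp a_s}{r^2}.
\end{equation}
We write $\psi=(\psi^+,\psi^-)$, so that $|\psi|^2=2|\nabla u|^2$.

\section{The Cauchy problem}

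The local theory is that of \cite{CSU,BIKT}. We include the argument because we need it for every degree and energy. Let $S_J(u)=\|\nabla u\|_{L^4(J\times\R^2)}$.

\begin{prop}\label{CT}
The flow of regular solutions extends uniquely to a continuous local flow on $\cE$, which solves \eqref{prof} and conserves the energy. If $I=(t_-,t_+)$ is the lifespan of a solution $u$, then:

i) $S_J(u)<\infty$ for compact $J\subset I$. If $u_0-\vec k$ is Schwartz, then $u$ is regular on $I$.

ii) Let $0\in J\subset I$ be an interval with $S_J(u)<\infty$, and let $u_n(0)\to u_0$ in $\cE$. Then $u_n$ is defined on $J$ for large $n$, and $\phi_n^\pm\to\phi^\pm$ in $L^\infty(J;L^2)$.

iii) If $t_+<\infty$, then $S_{[0,t_+)}(u)=\infty$, and $u(t_n)$ does not converge in $\cE$ for any $t_n\to t_+$.
\end{prop}

\begin{proof}
Data in $\vec k+\bigcap_nH^n(\R^2)$ have a unique local solution in the same class, on a time interval controlled by $\|\nabla u_0\|_{H^2(\R^2)}$ \cite{SSB,McG}. The covariant derivatives $\Psi_n$ of order $n$ of $\nabla u$ solve covariant Schr\"odinger equations with sources $O(|\Psi_{n_1}||\Psi_{n_2}||\Psi_{n_3}|)$, $n_1+n_2+n_3=n$. The Gagliardo--Nirenberg inequalities give the usual bound $\frac d{dt}\|\Psi_n\|_{L^2_x}\les_n\|\nabla u\|_{L^\infty_x}^2\|\Psi_n\|_{L^2_x}$. So the solution continues as long as $\nabla u\in L^2L^\infty_x$. Energy estimates with weights $\la x\ra^l$, by induction on $l$, propagate Schwartz decay.

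By \eqref{ode}, \eqref{A0} and Hardy's inequalities, for maps of energy at most $E$ with the same $a_0$,
\begin{equation}\label{Vest}
\begin{split}
\|V^\pm\|_{L^2_x}+\|r^{-2}\cV\|_{L^2_x}&\les\|\psi\|_{L^4_x}^2,\\
\|V^\pm-\tilde V^\pm\|_{L^2_x}&\les_E(\|\psi\|_{L^4_x}+\|\tilde\psi\|_{L^4_x})\|\psi-\tilde\psi\|_{L^4_x}+\|\psi\|_{L^4_x}^2\|\psi-\tilde\psi\|_{L^2_x}.
\end{split}
\end{equation}
Since $H_k$ is the Laplacian on functions $e^{ik\theta}f(r)$, it obeys the Strichartz estimate with data in $L^2_x$, source in $L^{4/3}L^{4/3}_x$ and solution in $L^\infty L^2_x\cap L^4L^4_x$.

Suppose that $u$ is regular on a bounded interval $J=[0,t_1)$ and $S_J(u)<\infty$. By \eqref{psieq} and \eqref{Vest}, $\psi(t)$ converges in $L^2_x$ as $t\to t_1$. By \eqref{Teq} we have $\tau_t=iH_m\tau+ir^{-2}\cV\tau$, so $\tau\in L^\infty L^2_x\cap L^4L^4_x$. Given $\epsilon>0$, choose $M$ such that $\|(|\nabla u|-M)_+\|_{L^2_x}\le\epsilon$ on $J$. Ladyzhenskaya's inequality for this function gives
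\[
\|\nabla u\|_{L^4_x}^2\les\epsilon\|\nabla^2u\|_{L^2_x}+ME^{1/2}.
\]
As $|\Delta u|\le|\tau|+|\nabla u|^2$, we get in turn $\nabla^2u\in L^\infty L^2_x$, $\Delta u\in L^4L^4_x$ and $\nabla u\in L^4L^\infty_x$. Hence $u$ stays regular past $t_1$.

Schwartz data are dense in $\cE$. Let a sequence of them converge to $u_0$, and choose an interval on which the free evolution of $\psi(u_0)$ is small in $L^4L^4_x$. By \eqref{Vest}, a continuity argument and the last paragraph, the regular solutions exist on this interval, and their fields form a Cauchy sequence in $L^\infty L^2_x\cap L^4L^4_x$. Lemma \ref{homeo} gives a limit which is continuous in $\cE$, and the time of existence is uniform near $u_0$. This defines the flow and proves i). Part ii) follows by splitting $J$ into finitely many intervals on which $S(u)$ is small. Part iii) follows from the locally uniform time of existence, because a finite $S_{[0,t_+)}(u)$ makes $\psi(t)$ converge in $L^2_x$.
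\end{proof}

\section{Momentum and truncated momentum}

For a parameter $\kappa\ge2$ we split $\phi=p+W$, where $p=G_\kappa(\kappa\phi-a\eta)$, and we set $q=e^{-s}W$. Then
\begin{equation}\label{pW}
p_s=\kappa W-a\eta,\quad T=(\partial_s+\kappa)W,\quad Y=(\partial_s+\kappa+1)q,\quad \|p\|_{L^2}^2+\|W\|_{L^2}^2\les E .
\end{equation}
Thus $W$ has the regularity of $\phi$, but vanishes exactly when $u$ is harmonic. The following is our main estimate.

\begin{theo}\label{Mor}
There is $C_0=C_0(m)$ with the following property. Let $u$ be a solution of energy $E$ with lifespan $I$, and let $\kappa>C_0(1+E)^2$. Then
\begin{equation}\label{mor}
\int_I\Big(\kappa^2\|q\|_{L^2}^2+\kappa^{3/2}\|q\|_{L^\infty}^2+\|e^{-s}\phi^+\phi^-\|_{L^2}^2\Big)dt\les\kappa E .
\end{equation}
Moreover, $e^{-itH_1}q(t)$ converges in $L^2_x$ as $t\to t_+$.
\end{theo}

Until the last step of the proof, $u$ is regular and constants do not depend on $E$ or $\kappa$.

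\subsection{The virial identity}

\begin{lema}\label{virial}
The momentum $P=\la i\phi,T\ra=\Im\int\bar\phi T$ satisfies
\[
\frac{dP}{dt}=2\|Y\|_{L^2}^2+\frac12\|e^{-s}\phi^+\phi^-\|_{L^2}^2 .
\]
\end{lema}

\begin{proof}
By \eqref{dt}, \eqref{DT} and two integrations by parts,
\[
\frac{dP}{dt}=-\la\tau_s,T\ra+\Big\la\tau,\ \phi_{ss}-a^2\phi+\tfrac12(|\phi|^2+|\eta|^2)\phi+\tfrac12(\phi^2-\eta^2)\bar\phi\Big\ra .
\]
Differentiating \eqref{T} gives $\phi_{ss}-a^2\phi=T_s-\frac12|\eta|^2\phi-\frac12\eta^2\bar\phi$. So the second entry of the last bracket is $T_s+\phi^+\phi^-\bar\phi$. We have $-\la\tau_s,T\ra=\la\tau,T_s\ra=\|Y\|_{L^2}^2$. Next, \eqref{T} gives $\Re(\bar T\phi^\pm)=\frac12\partial_s|\phi^\pm|^2\pm a|\phi^\pm|^2$. The terms containing $a$ therefore cancel in
\[
\Re(\bar T\phi^+\phi^-\bar\phi)=\tfrac12|\phi^+|^2\Re(\bar T\phi^-)+\tfrac12|\phi^-|^2\Re(\bar T\phi^+)=\tfrac14\partial_s|\phi^+\phi^-|^2 .
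\]
It remains to multiply by $e^{-2s}$ and integrate by parts.
\end{proof}

\subsection{The structure of the nonlinearity}
Let $\rho=|\phi|^2+|p|^2+|\eta|^2+|B|$, so that $\|\rho\|_{L^1}\les E$. The next lemma removes the derivative of $W$ from $\cV T$ without losing the factor $W$.

\begin{lema}\label{struct}
We can write $\cV T=\partial_sZ_0+\kappa Z_1$ and $\Re(\bar W\cV T)=\partial_s\Theta_0+\kappa\Theta_1$, where
\[
|Z_0|+|Z_1|\les\rho|W|,\qquad|\Theta_0|+|\Theta_1|\les\rho|W|^2 .
\]
\end{lema}

\begin{proof}
Let $\cN(z)=|z|^2z$, with real differential $\cN'(z)X=2|z|^2X+z^2\bar X$. Then
\[
\cV=\tfrac12\cN'(\phi)+U,\qquad UX=(|\eta|^2-B)X-\tfrac12\eta^2\bar X .
\]
The real linear map $U$ is symmetric. Also $|U|+|U_s|\les\rho$, because $\eta_s=-a\phi$ and $B_s=2B-h$. The first claim follows from two consequences of \eqref{T} and \eqref{pW}:
\begin{align*}
UT&=\partial_s(UW)+(\kappa U-U_s)W,\\
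\cN'(\phi)T&=\partial_s\big(\cN(\phi)-\cN(p)\big)+\kappa\cN'(p)W+\big(\cN'(\phi)-\cN'(p)\big)(a\eta).
\end{align*}

For the second claim write $T=W_s+\kappa W$. The term $\kappa W$ contributes to $\Theta_1$, and
$2\Re(\bar WUW_s)=\partial_s\Re(\bar WUW)-\Re(\bar WU_sW)$.
To treat the remaining term, consider
\[
\Theta(W,p)=\Re\big(\bar W\cN(p+W)\big)-\tfrac14|p+W|^4+\tfrac14|p|^4 .
\]
Its differential in $W$ is $X\mapsto\Re(\bar W\cN'(p+W)X)$. Hence
\[
\Re(\bar W\cN'(\phi)W_s)=\partial_s\Theta-\partial_p\Theta\cdot p_s .
\]
Now $\Theta$ is a homogeneous quartic polynomial which vanishes to second order at $W=0$. So $|\Theta|\les\rho|W|^2$ and $|\partial_p\Theta|\les\rho^{1/2}|W|^2$, while $|p_s|\les\kappa\rho^{1/2}$ by \eqref{pW}.
\end{proof}

We next derive the equation for $q$. We have $e^{2s}q_t=G_{\kappa-1}(e^sT_t)$, and \eqref{Teq} gives
\[
e^sT_t=i\big((\partial_s-1)^2-m^2\big)(\partial_s+\kappa+1)q+ie^{-s}\cV T .
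\]
Dividing this cubic polynomial in $\partial_s$ by $\partial_s+\kappa-1$, we obtain
\begin{equation}\label{qeq}
ie^{2s}q_t+q_{ss}=F_1+F_2,
\end{equation}
with
\[
F_1=(1+m^2+2\kappa)q-2(\kappa^2-m^2)G_{\kappa-1}q,\qquad F_2=-G_{\kappa-1}(e^{-s}\cV T).
\]
By Lemma \ref{struct},
\begin{equation}\label{Fest}
\|F_1\|_{L^2}\les\kappa\|q\|_{L^2},\qquad\|F_2\|_{L^1}\les E\|q\|_{L^\infty}.
\end{equation}
We will use the Sobolev and H\"older norms
\[
\|q\|_\cH=\|\la D/\kappa\ra^{1/3}q\|_{L^2},\qquad
\|q\|_\cC=\|q\|_{L^\infty}+\sup_{s\ne s'}\frac{|q(s)-q(s')|}{|\kappa(s-s')|^{1/20}} .
\]
The following linear estimate, proved in the Appendix, gains a quarter of a derivative over the Sobolev embedding.

\begin{lema}\label{lin}
If $\kappa\ge1$ and $q$ is a smooth solution of \eqref{qeq} on $[t_0,t_1]\times\R$, with arbitrary $F_1,F_2$, then
\[
\|q\|_{L^2\cC}\les\kappa^{-\frac14}\|e^sq(t_0)\|_{L^2}+\kappa^{\frac14}\|q\|_{L^2\cH}+\kappa^{-\frac34}\|F_1\|_{L^2L^2}+\kappa^{-\frac12}\|F_2\|_{L^2L^1},
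\]
with an absolute constant.
\end{lema}

For a regular solution these norms are finite on compact time intervals. If $C_0$ is large, \eqref{Fest} allows us to absorb the last term, and we get
\begin{equation}\label{qC}
\|q\|_{L^2\cC}^2\les\kappa^{-1/2}E+\kappa^{1/2}\|q\|_{L^2\cH}^2 .
\end{equation}

\subsection{Proof of Theorem \ref{Mor}}
In the strip $|\Im\zeta|<1$ define the holomorphic functions
\[
f(\zeta)=\int_0^\zeta(1+x^2)^{-2/3}dx,\qquad K(\zeta)=\frac{f(\zeta)-\zeta}{\zeta^2},\qquad b(\zeta)=K(\zeta)+i\frac{f(\zeta)}\zeta .
\]
Uniformly in $|\Im\zeta|\le\frac12$, the function $f$ is a symbol of order $0$, and $K,b$ are symbols of order $-1$. The operator $\cK=\kappa^{-1}K(D/\kappa)$ is self-adjoint. The truncated momentum is
\[
P_\kappa=P+\la\cK T,T\ra .
\]
Since $K(\zeta)(1+i\zeta)=-i+b(\zeta)$, we have
\begin{equation}\label{KT}
\cK T=-iW+b(D/\kappa)W .
\end{equation}
Hence $P_\kappa=\la ip+b(D/\kappa)W,(\partial_s+\kappa)W\ra$. Moving the derivative to the left and using \eqref{pW}, we find
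\begin{equation}\label{Pbd}
|P_\kappa|\les\kappa E .
\end{equation}

We now compute $\frac d{dt}\la\cK T,T\ra=2\la\cK T,T_t\ra$ from \eqref{Teq}. A shift of contour gives $\cK T=e^s\kappa^{-1}K((D-i)/\kappa)Y$, and
\[
(\partial_s^2-m^2)(e^{-2s}T)=-e^{-s}\big((D+i)^2+m^2\big)Y .
\]
So the linear part of \eqref{Teq} contributes
\begin{multline*}
2\int\Im\Big[\kappa^{-1}K\Big(\frac{\xi+i}\kappa\Big)\big((\xi+i)^2+m^2\big)\Big]|\hat Y|^2d\xi\\
=2\int\kappa\Im f\Big(\frac{\xi+i}\kappa\Big)|\hat Y|^2d\xi-2\|Y\|_{L^2}^2+O(\|q\|_{L^2}^2).
\end{multline*}
Here we used that $K$ is real on $\R$, so that $\kappa^{-1}|\Im K((\xi+i)/\kappa)|\les(\kappa^2+\xi^2)^{-1}$. The term $-2\|Y\|_{L^2}^2$ cancels the first term in Lemma \ref{virial}. Since $|\arg(1+\zeta^2)|<\frac\pi2$ in the strip,
\[
\kappa\Im f\Big(\frac{\xi+i}\kappa\Big)=\int_0^1\Re f'\Big(\frac{\xi+iy}\kappa\Big)dy\ges\la\xi/\kappa\ra^{-4/3}.
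\]
By \eqref{pW}, the remaining integral is therefore at least $c\kappa^2\|q\|_\cH^2$.

By \eqref{KT}, the nonlinear part of \eqref{Teq} contributes
\[
-2\la W,e^{-2s}\cV T\ra+2\la\tilde q,ie^{-s}\cV T\ra,\qquad\tilde q=b((D-i)/\kappa)q .
\]
Symbols of order zero map H\"older spaces to $L^\infty$, so by scaling $\|\tilde q\|_{L^\infty}+\kappa^{-1}\|\tilde q_s\|_{L^\infty}\les\|q\|_\cC$. Lemma \ref{struct} and one integration by parts then bound both terms by $C\kappa E\|q\|_\cC^2$. Altogether,
\[
\frac{dP_\kappa}{dt}\ge c\kappa^2\|q\|_\cH^2+\frac12\|e^{-s}\phi^+\phi^-\|_{L^2}^2-C\|q\|_{L^2}^2-C\kappa E\|q\|_\cC^2 .
\]
We integrate over a compact time interval and use \eqref{qC} and \eqref{Pbd}:
\[
\kappa^2\|q\|_{L^2\cH}^2+\|e^{-s}\phi^+\phi^-\|_{L^2L^2}^2\les\kappa E+\kappa^{1/2}E^2+(1+\kappa^{3/2}E)\|q\|_{L^2\cH}^2 .
\]
For large $C_0$ the last term is absorbed. Together with \eqref{qC}, this proves \eqref{mor} for regular solutions.

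For the convergence of $q$ we use the linear estimate
\[
\|e^{itH_1}g\|_{L^2L^2}+\|e^{itH_1}g\|_{L^2L^\infty}\les\|g\|_{L^2_x}.
\]
The first bound follows from the Hankel representation, Plancherel's theorem in $t$, and $\int_0^\infty J_1(r)^2\frac{dr}r<\infty$. The second is Tao's estimate $\|e^{it\Delta}g\|_{L^2_tL^\infty_rL^2_\theta}\les\|g\|_{L^2(\R^2)}$ from \cite{Tao}. Equation \eqref{qeq} reads $(i\partial_t+H_1)q=r^{-2}(F_1-q+F_2)$, and $r^{-2}\,rdr=ds$. So duality and \eqref{Fest} give
\[
\|e^{-it'H_1}q(t')-e^{-itH_1}q(t)\|_{L^2_x}^2\les_\kappa\int_t^{t'}\big(\|q\|_{L^2}^2+\|q\|_{L^\infty}^2\big).
\]
By \eqref{mor} it follows that $[e^{-itH_1}q]_2\les_\kappa1$ in $L^2_x$.

A general solution is approximated by regular ones on compact subintervals of $I$, with $\phi^\pm$ and $W$ converging in $L^\infty L^2$. Both \eqref{mor} and the bound on the $2$-variation pass to the limit by lower semicontinuity. A function of finite $2$-variation has a limit at $t_+$. \qed

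\section{The decomposition into solitons}

From now on $\kappa=2C_0(1+E)^2$, and constants may depend on $E$. In particular $p$ and $\eta$ are bounded in $H^1$. We have $e^su_t=\Re(\overline{iY}\e)$, and multiplication by $\e$ is bounded on $H^{\pm1}$. Hence
\begin{equation}\label{ut}
\|e^su_t\|_{H^{-1}}\les\|q\|_{L^2}.
\end{equation}
Consequently, for $\zeta\in C_c^\infty(\R)$, $\sigma\in\R$ and $t<t'$,
\begin{equation}\label{slow}
\Big|\int\zeta(s-\sigma)\big(u(t',s)-u(t,s)\big)ds\Big|\les_\zeta e^{-\sigma}|t'-t|^{1/2}\|q\|_{L^2([t,t'];L^2)} .
\end{equation}

\begin{lema}\label{neck}
If $|\eta|\le m/2$ on an interval $J$, possibly unbounded, then
\[
\int_J(|p|^2+|\eta|^2)\les\sum_{s\in\partial J}|\eta(s)|+\min\big(\|W\|_{L^2(J)},\|W\|_{H^{-1/4}}\big).
\]
\end{lema}

\begin{proof}
On $J$ the function $a$ has one sign and $|a|\ge m/2$. We integrate the identity
\[
\partial_s\Re(p\bar\eta)=-a(|p|^2+|\eta|^2)+\Re\big(\bar W(\kappa\eta-ap)\big).
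\]
Here $\kappa\eta-ap$ is bounded in $H^1$, and multiplication by $1_J$ is bounded on $H^{1/4}$, uniformly in $J$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{SR}]
\emph{Step 1. The radiation when $t_+=\infty$.} A solution of $(i\partial_t+H_k)y=0$ in $L^2_x$ has the classical asymptotic form $t^{-1}e^{ir^2/4t}g(r/t)+o(1)$. Up to normalization, $g$ is the Hankel transform of the data, so every $g\in L^2(rdr)$ occurs for every $k$. Theorem \ref{Mor} thus gives $W_+\in L^2$ with
\[
W(t,s)=e^{ie^{2s}/4t}\,W_+(s-\log t)+o_{L^2}(1).
\]
Approximating $W_+$ by test functions and integrating by parts, we see that $W(t)\to0$ in $H^{-1}$, and hence in $H^{-1/4}$. The operator $e^{-s}(\partial_s-m)$ intertwines $H_m$ with $H_{m+1}$, and $\partial_s-m:H^1\to L^2$ is invertible. So we can choose $z_+\in H^1$ such that $z=e^{itH_m}z_+$ satisfies $(\partial_s-m)z-W\to0$ in $L^2$. It follows that
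\begin{equation}\label{rad}
\|W-z_s\|_{L^2}+\|z\|_{L^2\cap L^\infty}+\|W\|_{H^{-1/4}}+\|W\|_{L^2(s\le\frac12\log t)}\to0 .
\end{equation}
Let $u_{rad}$ be the free wave determined by $z$.

\emph{Step 2. The radiation when $t_+<\infty$.} Now $W(t)\to W^*$ in $L^2$, by Theorem \ref{Mor}. The profiles $u(t)$ are uniformly H\"older continuous. So \eqref{slow}, with $\zeta$ an approximate identity, shows that they converge uniformly on every half line $[s_0,\infty)$. The limit $u^*$ lies in $\cE$ by Fatou's lemma. Lemma \ref{neck} shows that the $L^2$ tails of $p$ and $\eta$ at $+\infty$ are uniformly small as $t\to t_+$. Thus $p,\eta$ are precompact in $L^2(s_0,\infty)$, and so are $u_\perp$ and $u_s=\Re(\overline{(p+W)}\e)$. We conclude that $u(t)\to u^*$ in the norm of $\cE$ restricted to any half line $[s_0,\infty)$.

\emph{Step 3. Extraction of the solitons.} If $t_+=\infty$, let $\Omega=\R$. Otherwise let $\Omega$ be a half line $(-\infty,s_0]$ on which $|u^*_\perp|\le\frac14$. Take any sequence $t_n\to t_+$, write $u_n=u(t_n)$ and so on, and let
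\[
\Sigma_n=\{s\in\Omega:|\eta_n(s)|\ge m/2\}.
\]
As $\eta_n$ is bounded in $H^1$, this set is covered by a bounded number of unit intervals. Along a subsequence there are $N\ge0$ points $s_n^1<\dots<s_n^N$ in $\Sigma_n$ whose mutual distances tend to infinity, and such that $\Sigma_n$ stays within a bounded distance from them. If $t_+<\infty$, they all tend to $-\infty$ by Step 2. In both cases $W_n(\cdot+s_n^j)\rightharpoonup0$.

We may assume that $(u_n,\e_n,p_n,\eta_n)(\cdot+s_n^j)$ converges locally uniformly. By \eqref{ode} and \eqref{pW}, the limit is a profile of finite energy with a parallel frame, for which $\phi=p$, $T=0$ and $|\eta(0)|\ge m/2$. It is therefore a soliton $Q^j$. Set $Q_n^j=Q^j(\cdot-s_n^j)$.

If $t_+=\infty$, then $e^{s_n^j}=o(\sqrt{t_n})$. Otherwise we use \eqref{slow} with $t$ fixed, $t'=t_n$ and $\sigma=s_n^j$. Along a subsequence this gives $|\int\zeta(Q^j-\vec k)|\les\|q\|_{L^2([t,\infty);L^2)}$. Letting $t\to\infty$ we get $Q^j=\vec k$, which is false. If $t_+<\infty$, then $e^{s_n^j}=o(\sqrt{t_+-t_n})$. Otherwise \eqref{slow}, with $t=t_n$ and $t'\to t_+$, would give $Q^j=u^*(-\infty)$.

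\emph{Step 4. Convergence in $\cE$.} The function
\[
d_n=\Big|\Re(\bar p_n\e_n)-\sum_j\partial_sQ_n^j\Big|+\Big|u_{n\perp}-\sum_jQ_{n\perp}^j\Big|
\]
tends to zero uniformly on the intervals $|s-s_n^j|\le A$, for each $A$. At their endpoints, $\limsup|\eta_n|\les e^{-mA}$. We apply Lemma \ref{neck} on the complementary intervals, and let $n\to\infty$ and then $A\to\infty$.

If $t_+=\infty$, this and \eqref{rad} give $\|d_n\|_{L^2}\to0$. By Step 3, $\eta_n\to0$ in $L^2(s\ge\frac12\log t_n)$. So $\e_n\to\vec i+i\vec j$ uniformly there, by \eqref{tail}. Then \eqref{rad} gives $\Re(\bar W_n\e_n)-\partial_su_{rad}(t_n)\to0$ in $L^2$.

If $t_+<\infty$, we get instead, for each $s_1\in\Omega$,
\[
\limsup_{n\to\infty}\|d_n\|_{L^2(-\infty,s_1)}^2\les|u^*_\perp(s_1)|+\|W^*\|_{L^2(-\infty,s_1)} .
\]
The right side tends to zero as $s_1\to-\infty$, and so do the contributions of $W_n$ and $u^*$ on $(-\infty,s_1)$. On $[s_1,\infty)$ we use Step 2.

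Since $u_s=\Re(\bar p\e)+\Re(\bar W\e)$, in both cases the two $L^2$ terms of the norm in \eqref{res} tend to zero along our subsequence. In particular, the horizontal components converge uniformly. The function $u_3$ keeps its sign on each complementary interval. Hence $Q^j(+\infty)=Q^{j+1}(-\infty)$, and $Q^N(+\infty)$ equals $\vec k$, respectively $u^*(-\infty)$. So the signs alternate, and the third component converges uniformly as well.

\emph{Step 5. Continuous time.} The decomposition gives $E=4\pi mN+\pi\|W_+\|_{L^2}^2$, respectively $E=4\pi mN+E(u^*)$. Thus $N$ and the signs do not depend on the sequence. If $t_+<\infty$, then $N\ge1$ by Proposition \ref{CT} iii). Note that $\int\sech^2(ms)\,ds=2/m$, and define
\[
\int_{-\infty}^{\sigma_j(t)}|u_\perp(t)|^2=\frac{2j-1}m,\qquad\alpha_j(t)=\arg u_\perp(t,\sigma_j(t)).
\]
Along any subsequence as above, these parameters differ by $o(1)$ from those of $Q_n^j$, and $|u_\perp(t_n,\sigma_j(t_n))|\to1$. Every sequence $t_n\to t_+$ has such a subsequence. Hence the parameters are well defined and continuous near $t_+$, and all the claims hold as $t\to t_+$.
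\end{proof}

\section{Modulation and global existence}

Here we prove Theorem \ref{GR} by following the outermost soliton. For $m\ge3$ we correct its scale by a term linear in the remainder, as is done near one soliton in \cite{GNT}. For $m=2$ we take from \cite{BPT} the view that the modulation equations are driven by a function with half a time derivative. We handle them with the following inequality of Young type, proved in the Appendix.

\begin{lema}\label{young}
Let $J$ be a compact interval, $f\in C(J;H^1)$, $y\in C^1(J;H^{-1})$, and $\dot\Gamma=\la f,\dot y\ra$. Then, for every $\ell>0$,
\[
[\Gamma]_2\les\big(\|f\|_{L^\infty H^1}+[f]_2\big)\big(\ell^{-1/2}\|y\|_{L^2H^{-1}}+\ell^{1/2}\|\dot y\|_{L^2H^{-1}}\big).
\]
\end{lema}

\subsection{Setup}
Suppose that $m\ge2$ and $t_+<\infty$. After applying $u\mapsto(u_1,-u_2,-u_3)$ to the map and its frame if necessary, which does not change $q$ or $\phi^+\phi^-$, we have $\iota_N=+$. By scaling we may assume $u_3^*\ge0.9$ on $(-\infty,0]$. By \eqref{mor},
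\[
g=1+\|q\|_{L^2}+\|q\|_{L^\infty}+\|e^{-s}\phi^+\phi^-\|_{L^2}\in L^2(0,t_+).
\]
The function $\sigma_N$ is continuous and tends to $-\infty$. So for large integers $L$ there are nonoverlapping compact intervals $I_L$, approaching $t_+$, on which $\sigma_N$ goes from $-L$ to $-L-1$ and stays between these values. We will show that
\begin{equation}\label{cost}
\int_{I_L}g^2dt\ges\frac1L .
\end{equation}
Summing in $L$ gives a contradiction. Negative times are covered by the symmetry $u(t)\mapsto(u_1,-u_2,u_3)(-t)$.

Replace $u$ by $u(e^{-2L}t,s-L)$, and rescale $I_L$ accordingly. The integral in \eqref{cost} is unchanged if the constant $1$ in $g$ is replaced by $e^{-L}$, as we do from now on. All bounds below are uniform in $L$ and in $t\in I_L$, and $o(1)$ refers to $L\to\infty$. By Theorem \ref{SR}, $u$ is within $o(1)$ of $Q^+_{\sigma_N+L,\alpha_N}$ in $H^1_{loc}$, and $a\ge\frac32$ on $[1,L]$.

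Fix $\zeta\in C_c^\infty(0,1)$ with integral one. Define $\gamma=(\sigma,\alpha)\in C^1(I_L;\R^2)$, $Q$ and $\ve$ by
\[
e^{m\sigma+i\alpha}=\int\zeta\,e^{ms}\frac{u_\perp}{1+u_3}\,ds,\qquad Q=Q^+_{\sigma,\alpha},\qquad\ve=u-Q .
\]
This formula recovers the parameters of an exact soliton. Hence $\sigma=\sigma_N+L+o(1)$, and $\ve=o(1)$ locally uniformly. By \eqref{ut}, $|\dot\gamma|\les g$.

\begin{lema}\label{coer}
We have $\|e^{-s}\ve\|_{H^1(0,L)}\les g$. If $m=2$, then also $\|e^s\ve\|_{H^1(-\infty,0)}\les g$.
\end{lema}

\begin{proof}
By \eqref{T}, $\ve_s=-m(u_3u-Q_3Q)+\Re(\overline{\phi^-}\e)$. Therefore
\[
|\ve_s|\les|\ve|+|\phi^-|,\qquad\Big|\partial_s|\ve|+\frac m2(u_3+Q_3)|\ve|\Big|\le|\phi^-| .
\]
We have $Q_3-1\le u_3+Q_3\le Q_3+1$. The lower bound is integrable on $\R_+$, and the upper bound on $\R_-$. Thus $|\ve(s)|\les|\ve(0)|+|\int_0^s|\phi^-||$ for all $s$. On $[0,1]$ the derivative of $e^{ms}u_\perp/(1+u_3)$ is $O(|\phi^-|)$, so $|\ve(0)|\les\|\phi^-\|_{L^2(0,1)}$. By Young's convolution inequality, it now suffices to bound $e^{-s}\phi^-$ in $L^2(0,L)$ and, for $m=2$, $e^s\phi^-$ in $L^2(-\infty,0)$.

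The functions $y^\pm=\phi^\pm-W=p\pm\eta$ are bounded in $H^1$ and satisfy
\begin{equation}\label{yeq}
(\partial_s\pm a)y^\pm=(\kappa\mp a)W .
\end{equation}
Integrating backward from $L$, we get
\[
|y^-(s)|\les e^{-\frac32(L-s)}+\int_s^Le^{-\frac32(s'-s)}|W(s')|\,ds',\qquad0\le s\le L .
\]
Hence $\|e^{-s}\phi^-\|_{L^2(0,L)}\les e^{-L}+\|q\|_{L^2}\le g$.

Let $m=2$. Both $\phi^-$ and $W$ are $o(1)$ in $L^2(0,1)$. So $y^-(0)=o(1)$, and $|y^+(0)|=2|\eta(0)|+o(1)\ges1$. By \eqref{yeq}, $\partial_s|y^+|\le2|y^+|+Cge^s$. Integrating over $[s,0]$ gives $e^{2s}\les|\phi^+|+ge^s$ for $s\le0$. We multiply by $e^{-s}|\phi^-|$ and obtain
\[
e^s|\phi^-|\les e^{-s}|\phi^+\phi^-|+g|\phi^-| .
\]
The right side is $O(g)$ in $L^2$.
\end{proof}

\subsection{The modulation equations}
Let $\Lambda u=u_{ss}+m^2u_3\vec k$. Then $\Lambda Q=\nu Q$ with $\nu=m^2(2Q_3^2-1)$, and
\begin{equation}\label{expand}
e^{2s}u_t=Q\times(\Lambda-\nu)\ve+\partial_s(\ve\times\ve_s)+m^2\ve_3\,\ve\times\vec k .
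\end{equation}
Let $0\le\vartheta\le1$ be smooth, equal to $0$ for $s\le0$ and to $1$ for $s\ge1$. Put $\chi(s)=\vartheta(L-s)$ and
\[
X_0=\vec k-\vartheta Q,\qquad X_1=\partial_\sigma Q,\qquad X_2=\partial_\alpha Q .
\]
We claim that
\begin{equation}\label{mod}
\int\chi e^{2s}X_i\cdot u_t\,ds=O(g^2)\qquad\text{for }i=0,\text{ and also for }i=1,2\text{ if }m=2 .
\end{equation}
To see this, pair \eqref{expand} with $\chi X_i$ and integrate by parts. For the linear term we use
\begin{gather*}
X_0\times Q=X_2,\qquad X_1\times Q=-mX_2,\qquad X_2\times Q=m^{-1}X_1,\\
(\Lambda-\nu)X_2=0,\qquad(\Lambda-\nu)X_1=-\nu_sQ,\qquad Q\cdot\ve=-\tfrac12|\ve|^2 .
\end{gather*}
Terms in which a derivative falls on $\chi$ are $O(e^{-mL})=O(g^2)$. All others are bounded by a constant times
\[
\int_{-\infty}^Le^{-m|s|}\big(|\ve|^2+|\ve_s|^2\big)ds .
\]
For $i=0$ the region $s<0$ does not contribute, since there $X_0=\vec k$ is constant and orthogonal to $\ve\times\vec k$. There is no boundary term at $-\infty$, because $\vec k\cdot(\ve\times\ve_s)\in L^1$. Lemma \ref{coer} now gives \eqref{mod}.

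\begin{proof}[Proof of \eqref{cost} for $m\ge3$]
Let
\[
M=\int\chi e^{2s}\big(Q_3-1+X_0\cdot\ve\big)ds .
\]
Since $X_0\cdot Q_t=\partial_tQ_3$, we have $\dot M=\int\chi e^{2s}(X_0\cdot u_t-\vartheta Q_t\cdot\ve)$. By \eqref{mod} and Lemma \ref{coer},
\[
|\dot M|\les g^2+g\int_0^Le^{(2-m)s}|\ve|\,ds\les\sqrt L\,g^2 .
\]
On the other hand $e^{2s}|X_0|\les e^{-|s|}$, so $M=-c_me^{2\sigma}+o(1)$ with $c_m=\int e^{2s}(1-\tanh ms)\,ds>0$. Across $I_L$ the parameter $\sigma$ moves from $o(1)$ to $-1+o(1)$. Hence $\int_{I_L}g^2\ges L^{-1/2}$.
\end{proof}

\begin{proof}[Proof of \eqref{cost} for $m=2$]
Let $n_i=\int\chi e^{2s}|X_i|^2\approx1$ for $i=1,2$. Choose smooth $\chi_l=\chi_0(\cdot-l)$, supported in $(l-1,l+1)$, with $\sum_{l\in\Z}\chi_l^2=1$. As $X_1\cdot X_2=0$, the relation \eqref{mod} becomes
\[
\dot\gamma_i=\sum_{l\le L}\la f_{i,l},\dot y_l\ra+O(g^2),\qquad f_{i,l}=-n_i^{-1}\chi_le^{2s}X_i,\qquad y_l=\chi\chi_l\ve .
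\]
As a function of $\gamma$ with values in $H^1$, $f_{i,l}$ is bounded and Lipschitz with constant $O(\min(1,e^{4l}))$. Apply Lemma \ref{young} with $\ell=\max(1,e^{2l})$, and denote the last factor in its conclusion by $c_l$. By \eqref{ut}, Lemma \ref{coer} and $|Q_t|\les ge^{-2|s|}$,
\[
\sum_{0\le l\le L}c_l^2\les\|g\|_{L^2(I_L)}^2,\qquad c_l\les e^{-l}\|g\|_{L^2(I_L)}\quad(l<0).
\]
Summing in $l$, we arrive at
\[
[\gamma]_2\les\big(1+[\gamma]_2\big)\sqrt L\,\|g\|_{L^2(I_L)}+\|g\|_{L^2(I_L)}^2 .
\]
Since $\frac12\le[\gamma]_2<\infty$, this gives \eqref{cost}. Theorem \ref{GR} is proved.
\end{proof}

\section{Proof of the threshold theorem}

\begin{prop}\label{L4}
If a solution of energy $E$ satisfies $u_3\ge-1+\delta$ on a time interval $J$, where $\delta>0$, then $S_J(u)\le C(m,E,\delta)$.
\end{prop}

\begin{proof}
We allow constants to depend on $\delta$. The function $m-a=|\eta|^2/(m+a)$ is bounded in $L^1$. So \eqref{yeq}, integrated from $-\infty$, gives $|\phi^+-W|\les G_m|W|$, and therefore $\|e^{-s}\phi^+\|_{L^2}\les\|q\|_{L^2}$. Since $|\phi^+-\phi^-|\le2m$, we have $|\phi^+|^2\le|\phi^+\phi^-|+2m|\phi^+|$. Thus \eqref{mor} yields
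\[
\int_J\int e^{-2s}|\phi^+|^4\,ds\,dt\les1 .
\]
We recover $\eta$ as in \cite{BIKT}. By \eqref{ode}, the function $\omega=|\eta|/(m+a)$ satisfies $|\omega_s-m\omega|\le\delta^{-1}|\phi^+|$. Hence
\[
|\eta(s)|\les\int_s^\infty e^{m(s-s')}|\phi^+(s')|\,ds',
\]
and $\|e^{-s/2}\eta\|_{L^4}\les\|e^{-s/2}\phi^+\|_{L^4}$ because $m>\frac12$. Finally, $\|\nabla u\|_{L^4_x}^4\approx\int e^{-2s}(|\phi^+|^4+|\eta|^4)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{MT}]
i) In degree zero $a(\pm\infty)=m$. So at every time
\[
E\ge2\pi\int|\phi||\eta|\ge2\pi\int|a_s|\ge4\pi m\,(1-\inf u_3).
\]
Thus $u_3\ge-1+\delta$ with $\delta=2-E/(4\pi m)>0$. Propositions \ref{L4} and \ref{CT} give the $L^4$ bound, global existence and the persistence of regularity. Since $u$ stays away from $-\vec k$, we have $N=0$ in Theorem \ref{SR}, which means that $u$ scatters forward. Backward scattering follows by time reversal.

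ii) By truncating and translating a soliton, we find a smooth nondecreasing function $\varphi$ on $(-\infty,0]$, equal to $0$ near $-\infty$ and to $\pi$ near $0$, such that $v=(\sin\varphi,0,\cos\varphi)$ has energy less than $4\pi m+\epsilon/2$. For $\beta\in\R/2\pi\Z$ set
\[
u_0^\beta(s)=v(s)\quad(s\le0),\qquad u_0^\beta(s)=e^{\beta R}v(-s)\quad(s\ge0).
\]
These data are smooth, constant outside a compact set, of degree zero, and of energy less than $8\pi m+\epsilon$. Add two points $s=\pm\infty$ to the cylinder of pairs $(\beta,s)$, so that it becomes a sphere. Then $(\beta,s)\mapsto u_0^\beta(s)$ is a map of degree $\pm1$ from this sphere to $\S^2$.

Suppose that every $u^\beta$ scatters forward. Then $u_3^\beta\ge\frac12$ after some time $t_\beta$, and Proposition \ref{L4} gives $S_{[0,\infty)}(u^\beta)<\infty$. By Proposition \ref{CT} ii) and the formula $a=m-\int_s^\infty\Re(\phi\bar\eta)$, we have $u_3^{\beta'}>0$ for all $t\ge t_\beta$ and all $\beta'$ near $\beta$. By compactness there is one time at which $u_3^\beta>0$ for every $\beta$. The flow is then a homotopy from a map of degree $\pm1$ to a map into a hemisphere, which is impossible.
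\end{proof}

\section{Appendix}

\begin{proof}[Proof of Lemma \ref{lin}]
We use Strichartz estimates on frequency dependent time scales, in the manner of Staffilani and Tataru \cite{ST}. Suppose first that $(i\partial_t+\partial_x^2)v=f_1+f_2$ on $[t_0,t_1]\times\R$. For every $\mu>0$,
\[
v(t)=e^{(t-t_0)(i\partial_x^2-\mu)}v(t_0)+\int_{t_0}^te^{(t-t')(i\partial_x^2-\mu)}(\mu v-if_1-if_2)(t')\,dt' .
\]
The one dimensional $L^4L^\infty$ Strichartz estimate gives
\[
\int_0^\infty e^{-\mu t}\|e^{it\partial_x^2}g\|_{L^\infty}^2dt\les\mu^{-1/2}\|g\|_{L^2}^2 .
\]
We apply this to the data and, after the Cauchy--Schwarz inequality in $t'$, to the source $\mu v-if_1$. For $f_2$ we use the dispersive estimate and $\int_0^\infty e^{-\mu t}t^{-1/2}dt\les\mu^{-1/2}$. The result is
\begin{equation}\label{flat}
\|v\|_{L^2L^\infty}\les\mu^{-\frac14}\|v(t_0)\|_{L^2}+\mu^{\frac14}\|v\|_{L^2L^2}+\mu^{-\frac34}\|f_1\|_{L^2L^2}+\mu^{-\frac12}\|f_2\|_{L^2L^1}.
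\end{equation}

Fix $\chi\in C_c^\infty(0,\infty)$ equal to $1$ on $[e^{-1},e]$. For $j\in\Z$ let $q_j(t,x)=q(e^{2j}t,j+\log x)$, and define $F_{1,j},F_{2,j}$ in the same way. By \eqref{qeq},
\[
(i\partial_t+\partial_x^2)(\chi q_j)=\partial_x(\chi_1q_j)+\chi_2q_j+x^{-2}\chi(F_{1,j}+F_{2,j}),
\]
with fixed $\chi_1,\chi_2\in C_c^\infty(0,\infty)$. Put $\chi_3=\chi$. Let $\Pi_\mu$, $\mu=\kappa,2\kappa,4\kappa,\dots$, be a Littlewood--Paley decomposition in $x$, in which $\Pi_\kappa$ contains all frequencies below $\kappa$. With the norms $\cC,\cH$ now taken in $x$,
\[
\|v\|_\cC\les\sum_\mu(\mu/\kappa)^{\frac1{20}}\|\Pi_\mu v\|_{L^\infty},\qquad\|\Pi_\mu v\|_{L^2}\les(\mu/\kappa)^{-\frac13}\|v\|_\cH .
\]
We apply \eqref{flat} to $\Pi_\mu(\chi q_j)$ and sum in $\mu$, which is possible because $\frac1{20}+\frac14<\frac13$. This gives
\begin{align*}
\|\chi q_j\|_{L^2\cC}\les{}&\kappa^{-\frac14}\|\chi q_j(e^{-2j}t_0)\|_{L^2}+\kappa^{\frac14}\sum_{i=1}^3\|\chi_iq_j\|_{L^2\cH}\\
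&+\kappa^{-\frac34}\|\chi F_{1,j}\|_{L^2L^2}+\kappa^{-\frac12}\|\chi F_{2,j}\|_{L^2L^1}.
\end{align*}
We multiply by $e^j$, which restores the original time variable, and take the $\ell^2$ norm in $j$. The left side then controls $\|q\|_{L^2\cC}$. On the right, the maps $q\mapsto(\chi_iq(j+\log x))_j$ are bounded from $\cH$ to $\ell^2\cH$, uniformly in $\kappa\ge1$, by interpolation between the orders $0$ and $1$. The other terms are summed using the bounded overlap of the cutoffs.
\end{proof}

\begin{proof}[Proof of Lemma \ref{young}]
Normalize the first factor to be $1$. If $|J|\le\ell$, the Cauchy--Schwarz inequality bounds even the total variation of $\Gamma$. Otherwise split $J$ into intervals $J_k=[t_k,t_{k+1}]$ with lengths between $\ell/2$ and $\ell$, and let
\[
\omega_k=\sup_{J_k}\|y\|_{H^{-1}}+\int_{J_k}\|\dot y\|_{H^{-1}}dt .
\]
Then $(\sum\omega_k^2)^{1/2}$ is bounded by a constant times the second factor. The total variation of $\Gamma$ on $J_k$ is at most $\omega_k$. For $j<l$,
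\[
\Gamma(t_l)-\Gamma(t_j)=\sum_{j\le k<l}\Big(\la f(t_k),y(t_{k+1})-y(t_k)\ra+O\big(\omega_k\operatorname{osc}_{J_k}f\big)\Big).
\]
Summation by parts and the Cauchy--Schwarz inequality bound this by $C(\sum_{j\le k<l}\omega_k^2)^{1/2}$. Each interval of an arbitrary partition of $J$ consists of a union of consecutive $J_k$ and at most two subintervals of single $J_k$. Squaring and summing the corresponding bounds gives $[\Gamma]_2^2\les\sum\omega_k^2$.
\end{proof}

\end{document}
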